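# A central limit theorem for the zeros of random trigonometric polynomials and Riemannian random waves with general coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of zeros of a random trigonometric polynomial is asymptotically normal for every i.i.d. centred coefficient law with a finite fourth moment, including random signs. Among laws of finite variance, the fourth moment is necessary for fluctuations of order $\sqrt n$, and heavier power tails give stable limits. This is the one-dimensional case of a central limit theorem for the nodal volume of band-limited random waves on any closed smooth Riemannian manifold, in any orthonormal eigenbasis. The coefficients need not be symmetric or have a density.

## 1. Introduction

Throughout, the coefficients are independent copies of a real variable $\xi$ with $\mathbb E\xi=0$ and $\mathbb E\xi^2=1$.

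### Previous results

Let $\mathcal N_n$ be the number of zeros in $[0,2\pi)$ of $\sum_{k=1}^n(a_k\cos kx+b_k\sin kx)$. For Gaussian coefficients, Granville and Wigman [GW] proved a central limit theorem (CLT) with variance $\sim c_Gn$, where $c_G\approx0.558$; see also [AL, HSW]. Bally, Caramellino and Poly [BCP] discovered that the variance depends on $\mathbb E\xi^4$. Do, Nguyen and Nguyen [DNN] proved
$$\operatorname{Var}\mathcal N_n\sim\big(c_G+\tfrac2{15}(\mathbb E\xi^4-3)\big)n \tag{1}$$
when $\xi$ has sufficiently many moments. Angst and Poly [AP] proved a CLT for integrals of very smooth functions of the polynomial, for symmetric $\xi$ with six moments, and proposed nodal functionals as the next goal.

CLTs for real zeros with non-Gaussian coefficients are known for Kac-type polynomials [Ma, NV, DNO] and for Weyl polynomials [AN]. The proof in [AN] uses the fact that distant regions depend essentially on disjoint sets of coefficients. That fails for trigonometric polynomials, for which the CLT is part of [AN, Conjecture 1.2].

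On general manifolds, Gass [Ga] proved a law of large numbers for the Gaussian nodal volume. Stecconi and Todino [ST] found the order of its variance and asked whether a CLT holds. For non-Gaussian coefficients, Kabluchko, Sartori and Wigman [KSW] found the asymptotic expectation on real-analytic manifolds.

### New results

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $d\ge1$. Let $(\varphi_k)$ be any real orthonormal basis with $-\Delta\varphi_k=\lambda_k^2\varphi_k$. Fix $a\in[0,1)$. All sums over $k$ run over the $N$ indices with $a\lambda<\lambda_k\le\lambda$. Put
$$F_\lambda=\sum_k\xi_k\varphi_k,\qquad Z=\lambda^{d-1}\mathcal H^{d-1}(F_\lambda^{-1}(0)),\qquad V=\lambda^d\operatorname{vol}M,$$
with $Z=0$ if $F_\lambda\equiv0$.

Let $D=\{\omega\in\mathbb R^d:a<|\omega|\le1\}$ and $\nu=|D|/(2\pi)^d$, and let $\mu_j$ be the average of $|\omega|^j$ over $D$. Define
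$$\rho=\sqrt{\frac{\mu_2}{\pi d}}\,\frac{\Gamma(\frac{d+1}2)}{\Gamma(\frac d2)},\qquad \tau^2=\frac{\rho^2}{4\nu}\Big(\frac{\mu_4}{\mu_2^2}-1\Big),$$
$$w_k=\frac{\rho}{2\nu}\Big(\frac{\lambda_k^2}{\mu_2\lambda^2}-1\Big),\qquad L=\sum_kw_k(\xi_k^2-1).$$

Let $\delta=\lambda^{-d/2}\max_k\|\varphi_k\|_\infty$. Hörmander's bound [Hö] gives $\delta\le C\lambda^{-1/2}$. For $r=1,2$ consider the condition
$$V^r\,\mathbb P(|\xi|>t/\delta)\to0\quad\text{as }\lambda\to\infty,\text{ for every }t>0. \tag{T$_r$}$$
It always holds if $\mathbb E|\xi|^{2rd}<\infty$. If the $\varphi_k$ are uniformly bounded, as for the standard bases of the circle and of flat tori, then $\mathbb E|\xi|^{2r}<\infty$ suffices.

**Theorem 1.** *There is $\sigma>0$, depending only on $d$ and $a$ and given by (17), with the following property. Assume $\mathbb E\xi^4<\infty$ and $(\mathrm T_1)$. Let $m_\lambda$ be a median of $Z$. Then $m_\lambda\sim\rho V$ and*
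$$V^{-1/2}(Z-m_\lambda-L,\;L)\ \Rightarrow\ N(0,\sigma^2)\otimes N\big(0,\tau^2(\mathbb E\xi^4-1)\big).$$
*In particular $(Z-m_\lambda)/\sqrt V\Rightarrow N(0,\sigma_\xi^2)$, where $\sigma_\xi^2=\sigma^2+\tau^2(\mathbb E\xi^4-1)$.*

*If moreover $(M,g)$ is real-analytic and $(\mathrm T_2)$ holds, then $\mathbb EZ=m_\lambda+o(\sqrt V)$ and $\operatorname{Var}Z\sim\sigma_\xi^2V$.*

Thus four moments suffice for the CLT on every closed surface, and $2d$ moments suffice in dimension $d\ge3$. To my knowledge, the CLT on a general manifold is new even for Gaussian coefficients.

**Theorem 2.** *Assume $\mathbb E\xi^4=\infty$ and $(\mathrm T_1)$.*

*(a) If $(L-b_\lambda)/B_\lambda$ is tight for some constants $b_\lambda$ and $B_\lambda>0$, then $(Z-L-c_\lambda)/B_\lambda\to0$ in probability for some constants $c_\lambda$.*

*(b) There are no constants $c_\lambda$ for which $(Z-c_\lambda)/\sqrt V$ is tight.*

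**Corollary 3.** *For random trigonometric polynomials:*

*(a) If $\mathbb E\xi^4<\infty$, then (1) holds with a positive constant, and $(\mathcal N_n-\mathbb E\mathcal N_n)/\sqrt{\operatorname{Var}\mathcal N_n}\Rightarrow N(0,1)$.*

*(b) If $\mathbb E\xi^4=\infty$, then no centring makes $\mathcal N_n/\sqrt n$ tight.*

*(c) If $\mathbb P(|\xi|>t)\sim ct^{-\alpha}$ with $2<\alpha<4$, then for some $c_n$, $n^{-2/\alpha}(\mathcal N_n-c_n)$ converges to a nondegenerate stable law of index $\alpha/2$.*

Part (a) proves [AN, Conjecture 1.2] for this model. Part (c) shows that the extension to $2+\epsilon$ moments suggested there is false.

We do not treat monochromatic windows ($a\to1$), and we do not claim that $2d$ moments are necessary when $d\ge3$.

### Method

The main difficulty is to replace $Z$ by a smooth functional with error $o(\sqrt V)$. This involves scales below the range of the Berry–Esseen theorem, which [DNN] handles on the circle by Diophantine arguments. We instead bound the two-point characteristic function on average over positions and frequencies (Lemma 5). This uses only the local Weyl law and a triangle-inequality argument that goes back to Halász [Ha]. Integration by parts confines the small scales to the region where the gradient is small, and there the averaged bound is enough.

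For smooth functionals we follow the plan of [AP]: reduce to multilinear forms and apply an invariance principle. We make the reduction by Hoeffding's decomposition rather than by the Newton–Girard formula.

## 2. Preliminaries

We take $\lambda$ large, and constants $C,c>0$ do not depend on it. For random variables, $\|\cdot\|$ is the $L^2$ norm and $\operatorname{sd}$ is the standard deviation. We use $\hat H(s)=\int H(u)e^{-isu}du$. The letter $S\geq1$ always denotes a power of two. Fix
$$\varepsilon=\lambda^{-1/2},\qquad\theta=\frac1{4(d+1)},\qquad\kappa=\frac\theta8,\qquad\eta_*=\lambda^{-1/2+\theta},\qquad p_*=\lambda^{1/2-\theta/2}.$$

### Geometry

From now on we use the metric $\lambda^2g$. Then $M$ has volume $V$ and uniformly bounded geometry, and $Z$ is the nodal volume. Put $u_k=(\nu\lambda^d)^{-1/2}\varphi_k$, so that
$$\int u_ku_l=\frac{\mathbf 1_{k=l}}\nu,\qquad\int\nabla u_k\cdot\nabla u_l=\frac{\lambda_k^2}{\nu\lambda^2}\mathbf 1_{k=l}. \tag{2}$$
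Elliptic estimates on unit balls, applied to $u_k$ and to $\sum c_ku_k$, give
$$|\nabla^mu_k|\le C_m\delta\le C_m'\varepsilon,\qquad\sum_k|\nabla^mu_k|^2\le C_m. \tag{3}$$

Write $v_k=(u_k,\nabla u_k)\in\mathbb R^{1+d}$ in a measurable orthonormal frame. By (2) and duality,
$$\int\Big|\sum_k c_kv_k\Big|^2\le C\sum_k|c_k|^2,\qquad\sum_k\Big|\int hv_k\Big|^2\le C\int|h|^2. \tag{4}$$
Let $R(x,y)=\sum_kv_k(x)v_k(y)^{\mathsf T}$ and $Q(x,y)=\sum_k|v_k(x)|^2|v_k(y)|^2\le C\delta^2$. By (3), (4) and Cauchy–Schwarz,
$$\iint(|R|^2+Q)\le CV,\qquad\iint Q|R|\le C\delta V. \tag{5}$$

Hörmander's local Weyl law ([Hö]; see [CH] for this form) states that, uniformly on $M\times M$,
$$\sum_ku_k(x)u_k(y)=\frac1{|D|}\int_De^{i\omega_1\operatorname{dist}(x,y)}d\omega+O(1/\lambda).$$
Hence $N\sim\nu V$, and Weyl's law for the eigenvalues gives $\sum w_k^2\sim\tau^2V$. Interpolating with (3), we obtain two facts.

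- In normal coordinates the kernel converges in $C^\infty_{\rm loc}$ to $|D|^{-1}\int_De^{i\omega\cdot(x-y)}d\omega$, uniformly in the base point. In particular $R(x,x)\to\Sigma:=\operatorname{diag}(1,\mu_2/d,\dots,\mu_2/d)$.
- $\limsup_\lambda\sup_{\operatorname{dist}(x,y)\ge K}|R(x,y)|\to0$ as $K\to\infty$.

### Truncation

Call $T=T_\lambda\ge1$ *admissible* if $T\delta\to0$ and $N\mathbb P(|\xi|>T)\le1/2$. Such $T$ exist under $(\mathrm T_1)$. Fix one; it is enough that it be defined along a sequence $\lambda\to\infty$. **Until Section 6 we work conditionally on $\mathcal E=\{\max_k|\xi_k|\le T\}$.**

Conditionally, $\xi_k$ is a deterministic multiple $1+o(1)$ of $\zeta_k+\bar\zeta$, where the $\zeta_k$ are i.i.d. with mean $0$ and variance $1$, and $\bar\zeta$ is a constant. Cauchy–Schwarz applied to $\mathbb E\xi\mathbf 1_{|\xi|>T}$ gives $\bar\zeta=o(N^{-1/2})$. Also $|\zeta_k|\le CT$, the $\zeta_k^2$ are uniformly integrable, and
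$$1\le m_4:=\mathbb E\zeta_k^4\le CT^2.$$

The function $f=\sum(\zeta_k+\bar\zeta)u_k$ has the same zeros as $F_\lambda$. Put $J=(f,\nabla f)$. By (3), $\mathbb Ef\to0$ uniformly, with all derivatives. Since $T\delta\to0$, Bernstein's inequality and Sobolev embedding give, for all fixed $m,q$,
$$\mathbb Ee^{q|J(x)|}\le C_q,\qquad\mathbb E\|f\|^q_{C^m(B(x,3))}\le C_{m,q}. \tag{6}$$

For small complex $\alpha$ with $|\operatorname{Im}\alpha|\le C\delta$, write $\chi(\alpha)=\mathbb Ee^{i\alpha\zeta}$ and
$$e^{i\alpha\zeta}/\chi(\alpha)=1+i\alpha\zeta+\varrho.$$
Then $\mathbb E\varrho=0$. Taylor's formula and uniform integrability give, uniformly in $\lambda$,
$$\log\chi(\alpha)=-\tfrac12\alpha^2+o(|\alpha|^2),\qquad\|\varrho\|=o(|\alpha|)\qquad(\alpha\to0), \tag{7}$$
$$\|\varrho\|\le C\sqrt{m_4}\,|\alpha|^2,\qquad\big\|\varrho+\tfrac12\alpha^2(\zeta^2-1)\big\|\le CT\sqrt{m_4}\,|\alpha|^3. \tag{8}$$

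Let $\mathcal J$ be either $J(x)$ or, in normal coordinates, $(\partial_i^lf(x))_{0\le l\le m}$. Its covariance is uniformly nondegenerate because $D$ has interior. By (3) and (7), its characteristic function has modulus at most $e^{-c|t|^2}$ for $|t|\le c/\varepsilon$. Esseen's inequality bounds the probability of an $\varepsilon$-cube by $C\varepsilon^{\dim\mathcal J}\int_{|t|\le c/\varepsilon}|\mathbb Ee^{it\cdot\mathcal J}|dt$. Hence
$$\mathbb P(\mathcal J\in B)\le C_m\operatorname{vol}B\quad\text{for every box $B$ with all sides at least }\varepsilon. \tag{9}$$

### Near and far parts

Take a partition of unity $(\vartheta_j)$ with bounded derivatives, subordinate to $O(V)$ balls $B_j=B(x_j,2)$ of bounded overlap. For $\phi:\mathbb R^{1+d}\to\mathbb C$ set
$$I(\phi)=\int\phi(J(x))\,dx,\qquad I_j(\phi)=\int\vartheta_j(x)\phi(J(x))\,dx.$$
If $\phi(u,v)$ is radial in $v$, these do not depend on the frame.

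Call $(j,l)$ *far* if $\operatorname{dist}(x_j,x_l)>K$, where $K$ is a large constant, and *near* otherwise. Put $\Theta(x,y)=\sum_{\rm far}\vartheta_j(x)\vartheta_l(y)$. Both $\|I(\phi)\|^2$ and $\operatorname{Var}I(\phi)$ are sums over pairs $(j,l)$. In both, the near part is at most
$$CV\max_j\|I_j(\phi)\|^2\le CV\sup_x\mathbb E|\phi(J(x))|^2.$$

## 3. Two-point estimates

Call $t\in\mathbb C^{1+d}$ *low* if $|t|\le c_1/\varepsilon$ and $|\operatorname{Im}t|\le1$, where $c_1$ is a small constant. For low $t$ put $\chi_x(t)=\mathbb Ee^{it\cdot J(x)}$ and $\alpha_k=t\cdot v_k(x)$. Then
$$e^{it\cdot J(x)}=\chi_x(t)\prod_k(1+X_k(x)),\qquad X_k=Y_k+\varrho_k,\qquad Y_k=i\alpha_k\zeta_k, \tag{10}$$
where the $X_k$ are independent and centred. By (7), $|\chi_x(t)|\le Ce^{-c|t|^2}$, with $c$ independent of $c_1$ once $c_1$ is small. Using (4) for $Y_k$ and (8) for $\varrho_k$, every bounded deterministic $h$ satisfies
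$$\Big\|\sum_k\int hX_k\Big\|\le C(1+|t|)^2\sqrt{m_4V}\,\sup|h|. \tag{11}$$

**Lemma 4 (low frequencies).** *Let $c_1$ be small and $K$ large. For low $t,t'$ write $\chi_{xy}=\mathbb Ee^{it\cdot J(x)+it'\cdot J(y)}$. Then:*

*(a) $|\chi_{xy}|\le Ce^{-c(|t|^2+|t'|^2)}$ on the support of $\Theta$.*

*(b) $\big|\iint\Theta\,(\chi_{xy}-\chi_x(t)\chi_y(t'))\big|\le Cm_4Ve^{-c(|t|^2+|t'|^2)}$.*

*(c) $\operatorname{Var}\int e^{it\cdot J}\le Cm_4V$.*

*Proof.* Use primes for quantities attached to $(t',y)$. Put $z_k=\mathbb EX_kX_k'$, so that $\chi_{xy}=\chi_x(t)\chi_y(t')\prod(1+z_k)$. We have $|z_k|\le C|\alpha_k\alpha_k'|\le1/2$ and
$$z_k=-\alpha_k\alpha_k'+O\big(|\alpha_k|\,\|\varrho_k'\|+|\alpha_k'|\,\|\varrho_k\|\big),\qquad\sum_k\alpha_k\alpha_k'=t^{\mathsf T}R(x,y)t'.$$
Let $s_1=\sum z_k$ and $s_2=\sum|z_k|^2$. By (7) and the decay of $R$, on the support of $\Theta$ we have $|s_1|+s_2\le c'|t||t'|$, where $c'$ is as small as we wish. Since $\log\prod(1+z_k)$ differs from $s_1$ by at most $s_2$, (a) follows. For the same reason,
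$$\Big|\prod(1+z_k)-1-s_1\Big|\le(|s_1|^2+s_2)e^{|s_1|+s_2}.$$
By (8) and Cauchy–Schwarz,
$$|s_1|^2+s_2\le C(1+|t|+|t'|)^6(|R|^2+m_4Q).$$
By (5), this remainder contributes at most the bound in (b).

It remains to estimate $\iint\Theta\,\chi_x(t)\chi_y(t')s_1$. With $1$ in place of $\Theta$, this equals
$$\mathbb E\Big[\Big(\sum_k\int\chi_x(t)X_k\Big)\Big(\sum_k\int\chi_y(t')X_k'\Big)\Big],$$
and (11) applies. The difference is an integral over a set of measure $O(V)$, on which $|s_1|\le C|t||t'|$. This proves (b).

For (c), use (b) with $t'=-\bar t$ for the far part and (6) for the near part. ∎

Let $S_0$ be the largest power of two not exceeding $c_1/(4\varepsilon)$. Note that $p_*=o(S_0)$.

**Lemma 5 (high frequencies).** *Let $(j,l)$ be far, and on $B(x_j,3)$ and $B(x_l,3)$ use the orthonormalised frames of the normal coordinates. If $S\ge S_0$ and $p,p'\in\mathbb R^d$ satisfy $|p|,|p'|\le p_*$, then*
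$$\int_{B_j\times B_l}\int_{S/2\le|s|,|s'|\le2S}\big|\mathbb Ee^{i(s,p)\cdot J(x)+i(s',p')\cdot J(y)}\big|\,ds\,ds'\,dx\,dy\le CS^2\varepsilon^{2d+2}.$$

*Proof.* Let $\zeta'$ be an independent copy of $\zeta$. For $\alpha\in\mathbb R^N$ define
$$\mathsf d(\alpha)^2=\sum_k\mathbb E\big|1-e^{i\alpha_k(\zeta-\zeta')}\big|^2=2\sum_k\big(1-|\chi(\alpha_k)|^2\big).$$
Then $\mathsf d(\alpha-\alpha')\le\mathsf d(\alpha)+\mathsf d(\alpha')$ and $\prod|\chi(\alpha_k)|\le e^{-\mathsf d(\alpha)^2/4}$. By (7), there is $c_0>0$ such that $\mathsf d(\alpha)\ge|\alpha|_2$ whenever $|\alpha|_\infty\le c_0$.

In normal coordinates put $z=(s,Sx,s',Sy)\in\mathbb R^{2d+2}$ and
$$\alpha_k(z)=(s,p)\cdot v_k(x)+(s',p')\cdot v_k(y).$$
The integrand is $\prod|\chi(\alpha_k(z))|$. The derivatives of $\alpha_k$ with respect to $s$ and $Sx_i$ are
$$u_k(x)\qquad\text{and}\qquad\frac sS\,\partial_iu_k(x)+\frac1S\,\partial_i(p\cdot\nabla u_k)(x),$$
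and similarly for the other variables. The last term is $o(1)$ in $\ell^2$, by (3). The covariance of $(J(x),J(y))$ is uniformly nondegenerate when $K$ is large. So the differential of $\alpha:\mathbb R^{2d+2}\to\ell^2$ is bounded below. By (3), the first derivatives of $\alpha$ are $O(\varepsilon)$ in $\ell^\infty$, and the second derivatives are $O(1/S)=O(\varepsilon)$ in $\ell^2$.

Cover the domain of $z$ by $O((S\varepsilon)^{2d+2})$ closed cubes of side $c_2/\varepsilon$. If $c_2$ is small, any two points $z,z_0$ of one cube satisfy
$$|\alpha(z)-\alpha(z_0)|_\infty\le c_0,\qquad|\alpha(z)-\alpha(z_0)|_2\ge c|z-z_0|.$$
Choose $z_0$ to minimise $\mathsf d(\alpha(\cdot))$ on the cube. Then
$$c|z-z_0|\le\mathsf d\big(\alpha(z)-\alpha(z_0)\big)\le2\,\mathsf d(\alpha(z)).$$
So the integrand is at most $e^{-c|z-z_0|^2}$, and its integral over the cube is $O(1)$. Sum over the cubes and multiply by the Jacobian $O(S^{-2d})$. ∎

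For $\eta_*\le\eta\le1$, call a real function $b$ on $\mathbb R^d$ an *$\eta$-bump* if it is smooth, radial and supported in $|v|\le2\eta$, with $\int|\hat b|\le C$ and $|\nabla^mb|\le C_m\eta_*^{-m}$ for all $m$. Write $(H\otimes b)(u,v)=H(u)b(v)$.

**Lemma 6.** *Let $b$ be an $\eta$-bump and $S\le\lambda$. Let $H$ be a real Schwartz function with $|\hat H|\le C$ and $\operatorname{supp}\hat H\subset[-2S,2S]$. Put $\phi=H\otimes b$.*

*(a) $\mathbb E\phi(J(x))^2\le CS^2\max(\varepsilon,1/S)\,\eta$.*

*(b) If $S\ge S_0$ and $\hat H=0$ on $(-S/2,S/2)$, then $\|I(\phi)\|^2\le CVS^2\varepsilon\eta$.*

*(c) If $S=S_0$, then $\|I(\phi)\|^2\le CVS^2\varepsilon\eta+CV^2\eta^{2d}$.*

*Proof.* Partition $\mathbb R$ into intervals $U$ of length $\ell=\max(\varepsilon,1/S)$. By Plancherel's theorem,
$$\sum_U\sup_UH^2\le\ell^{-1}\int H^2+2\int|HH'|\le CS^2.$$
By (9), $\mathbb P(f(x)\in U,\ |\nabla f(x)|\le2\eta)\le C\ell\eta^d$. This proves (a), and (a) bounds the near parts in (b) and (c).

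For the far parts, write $\phi$ as a Fourier integral. Since $|\hat b(p)|\le C_m(\eta_*|p|)^{-m}$ and $\eta_*p_*=\lambda^{\theta/2}$, the frequencies $|p|>p_*$ contribute $O(\lambda^{-A})$ for every $A$.

In case (b), Lemma 5 bounds the rest by $CV^2S^2\varepsilon^{2d+2}$. This suffices because $V\varepsilon^{2d}=\operatorname{vol}_gM$ and $\varepsilon\le\eta$. In case (c), Lemma 4(a) and $|\hat b|\le C\eta^d$ bound the rest by $CV^2\eta^{2d}$. ∎

## 4. Smoothing the nodal volume

Fix a smooth radial $\beta$ with $\mathbf 1_{|v|\le1}\le\beta\le\mathbf 1_{|v|\le2}$. Fix a real even Schwartz function $\psi$ with $\hat\psi=1$ on $[-\frac12,\frac12]$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. Put
$$\psi_S(u)=S\psi(Su),\qquad h_S=\psi_{2S}-\psi_S,\qquad b_\eta(v)=|v|\big(1-\beta(v/\eta)\big),\qquad b_*=b_{\eta_*}.$$
Then $\hat h_S$ is bounded and supported in $S/2\le|s|\le2S$. Split $Z=Z^{\rm reg}+Z^{\rm sing}$, where
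$$Z^{\rm reg}=\int_{f=0}\big(1-\beta(\nabla f/\eta_*)\big)\,d\mathcal H^{d-1}.$$

**Proposition 7.** *There is an event $\mathcal G$ with $\mathbb P(\mathcal G^c)=O(V^{-2})$ and $\|Z^{\rm sing}\mathbf 1_{\mathcal G}\|=o(\sqrt V)$.*

*Proof.* In normal coordinates, cover each $B_j$ by a grid of cubes of side $\eta_*$. Fix a large integer $m$. Let $\mathcal G$ be the event that both of the following hold:

1. All derivatives of $f$ of order at most $m+1$ are bounded by $\lambda^\kappa$ on every $B(x_j,3)$.
2. For every cube and every direction $i$, there is $l\le m$ with $|\partial_i^lf|>d\lambda^\kappa\eta_*$ at the centre of the cube.

There are polynomially many cubes, and $\varepsilon\le\lambda^\kappa\eta_*\le\lambda^{-1/4}$. So (6) and (9) give $\mathbb P(\mathcal G^c)=O(V^{-2})$ when $m$ is large enough.

On $\mathcal G$, the derivative in condition 2 does not vanish on its cube. By Rolle's theorem, $f$ has at most $m$ zeros on each axis-parallel segment in the cube. The zero set in the cube is covered by the smooth hypersurfaces $\{\partial_1^lf=0\ne\partial_1^{l+1}f\}$, $l<m$. A unit normal $\mathbf n$ satisfies $\sum_i|\mathbf n_i|\ge1$. So the area formula for the $d$ coordinate projections bounds the nodal volume in the cube by $Cm\eta_*^{d-1}$.

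A cube contributes to $Z^{\rm sing}$ only if it contains a point with $f=0$ and $|\nabla f|\le2\eta_*$. In that case $|f|\le\eta^2$ and $|\nabla f|\le\eta$ on the whole cube, where $\eta=C\lambda^\kappa\eta_*$. Choose a Schwartz function $H_0\ge\mathbf 1_{[-1,1]}$ with $\operatorname{supp}\hat H_0\subset[-1,1]$. Put $H(u)=\eta^{-2}H_0(u/\eta^2)$ and $b(v)=\beta(v/\eta)$. Then, on $\mathcal G$,
$$Z^{\rm sing}\le C\eta_*^{-1}\eta^2\,I(H\otimes b).$$

We have $|\hat H|\le C$, $S_0\le\eta^{-2}$ and $2\eta^{-2}\le\lambda$. Decompose
$$H=H*\psi_{S_0}+\sum_{S_0\le S\le2\eta^{-2}}H*h_S.$$
Lemma 6(b) and (c) give $\|I(H\otimes b)\|\le C\eta^{-2}\sqrt{V\varepsilon\eta}+CV\eta^d$. Since $\eta_*^{d+1}=\lambda^{-d/2-1/4}$,
$$\|Z^{\rm sing}\mathbf 1_{\mathcal G}\|\le C\sqrt V\big(\lambda^{(\kappa-\theta)/2}+\lambda^{(d+2)\kappa-1/4}\big)=o(\sqrt V).\qquad∎$$

**Lemma 8.** *If $S^{-1/2+\kappa}\le\eta\le1$, then $\|I_j(h_S\otimes b_\eta)\|\le C_AS^{-A}$ for every $A$.*

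*Proof.* Since $\hat h_1$ vanishes near $0$, for each $m$ the function $h_1$ is the $m$-th derivative of a Schwartz function $H_m$. Where $\nabla f\ne0$, put $\mathcal D=|\nabla f|^{-2}\nabla f\cdot\nabla$. Then $h_S(f)=S^{1-m}\mathcal D^m[H_m(Sf)]$.

Integrate by parts $m$ times. On the support of $\vartheta_jb_\eta(\nabla f)$ we have $|\nabla f|\ge\eta$. Each step therefore costs at most one factor $\eta^{-1}$ from the vector field and one from differentiating a function of $\nabla f$. Thus
$$|I_j(h_S\otimes b_\eta)|\le C_mS(S\eta^2)^{-m}\big(1+\|f\|_{C^{m+1}(B_j)}\big)^{C_m}.$$
Now use $S\eta^2\ge S^{2\kappa}$ and (6). ∎

To handle the growth of $|v|$, let $W(v)=\int e^{\mathbf n\cdot v}d\mathbf n$, where $d\mathbf n$ is the uniform probability on the unit sphere of $\mathbb R^d$. Then $1/W$ is a radial Schwartz function. If $\gamma=\widehat{b/W}$ is integrable, then
$$H(u)b(v)=(2\pi)^{-1-d}\iiint e^{i(s,\,p-i\mathbf n)\cdot(u,v)}\,\hat H(s)\gamma(p)\,ds\,dp\,d\mathbf n. \tag{12}$$

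Let $\gamma_0$ and $\gamma_*$ correspond to $b=|v|$ and $b=b_*$. The Fourier transform of $|v|\beta(v)$ is $O((1+|p|)^{-d-1})$. By scaling, the transform of $|v|\beta(v/\eta)$ has $L^1$ norm $O(\eta)$. Hence $\gamma_0\in L^1$ and $\int|\gamma_*-\gamma_0|\le C\eta_*$.

As in Lemma 6, $\int_{|p|>p_*}|\gamma_*|=O(\lambda^{-A})$ for every $A$. By (6), we may discard these frequencies below.

Choose $p_S\ge S$ with $\int_{|p|>p_S}|\gamma_0|\le S^{-2}$. Define $\phi^S$ as the right side of (12) with $H=\psi_S$ and $\gamma=\gamma_0\mathbf 1_{|p|\le p_S}$. This function is real, even in $u$, radial in $v$, and independent of $\lambda$.

**Proposition 9.** *For each fixed $S$,*
$$\limsup_{\lambda\to\infty}\frac{\operatorname{sd}\big(Z^{\rm reg}-I(\phi^S)\big)}{\sqrt{m_4V}}\le CS^{-1/8}.$$

*Proof.* The function $u\mapsto\int_{f=u}(1-\beta(\nabla f/\eta_*))\,d\mathcal H^{d-1}$ is smooth and compactly supported, because the weight vanishes near the critical points of $f$. By the coarea formula, $I(\psi_S\otimes b_*)\to Z^{\rm reg}$ as $S\to\infty$. Hence
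$$Z^{\rm reg}-I(\psi_S\otimes b_*)=\sum_{S'\ge S}\Delta_{S'},\qquad\Delta_S=I(h_S\otimes b_*).$$
To estimate $\Delta_S$, put $\eta=\max(S^{-1/2+\kappa},\eta_*)$ and write $b_*=b_\eta+\eta b$. Here
$$b(v)=\eta^{-1}|v|\big(\beta(v/\eta)-\beta(v/\eta_*)\big)$$
is an $\eta$-bump.

*The range $S\ge S_0$.* By Lemma 8, the $b_\eta$ part of $\Delta_S$ has norm $O(VS^{-A})$. The other part vanishes unless $\eta=S^{-1/2+\kappa}>\eta_*$, which forces $S\le\lambda$. In that case Lemma 6(b) bounds its squared norm by
$$CVS^2\varepsilon\eta^3=CVS^{4\kappa}\varepsilon/\eta\le CV\lambda^{4\kappa-\theta}=CV\lambda^{-\theta/2}.$$
There are $O(\log\lambda)$ such values of $S$, so
$$\sum_{S\ge S_0}\|\Delta_S\|=o(\sqrt V). \tag{13}$$

*The range $S<S_0$.* Here $\eta=S^{-1/2+\kappa}$. By Lemmas 8 and 6(a), the near part of $\operatorname{Var}\Delta_S$ is at most $CV(S^{-1}+S\eta^3)\le CVS^{-1/4}$. In (12), the retained frequencies are low and have $|s|\ge S/2$. So Lemma 4(b) bounds the far part by $Cm_4Ve^{-cS^2}+O(\lambda^{-A})$. Hence $\operatorname{sd}\Delta_S\le CS^{-1/8}\sqrt{m_4V}$, and these bounds sum geometrically.

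Finally, for fixed $S$, (12) and Lemma 4(c) give
$$\operatorname{sd}\big(I(\psi_S\otimes b_*)-I(\phi^S)\big)\le CS(S^{-2}+\eta_*)\sqrt{m_4V}+o(1).\qquad∎$$

## 5. Smooth functionals

For a symmetric $q$-linear form $A$ on $\mathbb R^{1+d}$, put
$$c_A(k_1,\dots,k_q)=\int A[v_{k_1},\dots,v_{k_q}],\qquad P_q(A)=\sum_{k_1<\dots<k_q}c_A(k_1,\dots,k_q)\,\zeta_{k_1}\cdots\zeta_{k_q}.$$

**Proposition 10.** *Let $\phi(z)=\int e^{it\cdot z}\,d\mathfrak m(t)$, where $\mathfrak m$ is a fixed finite complex measure with compact support in $\{|\operatorname{Im}t|\le1\}$. Let $A_q$ be the $q$-th derivative at $0$ of $z\mapsto\mathbb E\phi(z+\mathbf g)$, where $\mathbf g\sim N(0,\Sigma)$. Then $\|P_q(A_q)\|^2\le C_\phi^qV/q!$ and, in $L^2$,*
$$I(\phi)-\mathbb EI(\phi)=\frac12\sum_kc_{A_2}(k,k)(\zeta_k^2-1)+\sum_{q\ge1}P_q(A_q)+o(\sqrt{m_4V}).$$

*Proof.* By Minkowski's inequality it suffices to treat $\phi(z)=e^{it\cdot z}$, uniformly for $t$ in a compact set. Then $A_q=\chi_\infty\,(it)^{\otimes q}$, where $\chi_\infty=e^{-t^{\mathsf T}\Sigma t/2}$. By (7), $\chi_x(t)\to\chi_\infty$ uniformly. Expand the product in (10) by degree in the $X_k$ and integrate over $x$. Degree $0$ gives the mean.

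*Degree 1.* By (11), replacing $\chi_x(t)$ by $\chi_\infty$ costs $o(\sqrt{m_4V})$. By (8), replacing $\varrho_k$ by $-\frac12\alpha_k^2(\zeta_k^2-1)$ costs $O(T\delta\sqrt{m_4V})$. What remains is the first sum in the statement plus $P_1(A_1)$. The bound on $P_1$ follows from (4).

*Degree $q\ge2$.* Let $\mathfrak H$ be the direct sum over $k$ of the spaces of centred $L^2$ functions of $\zeta_k$. View $X(x),Y(x),\varrho(x)$ as vectors in $\mathfrak H$; their norms are bounded. Define a linear map $\mathcal I_q:\mathfrak H^{\otimes q}\to L^2$ by
$$\mathcal I_q(X^1\otimes\dots\otimes X^q)=\frac1{q!}\sum_{k_1,\dots,k_q\text{ distinct}}X^1_{k_1}\cdots X^q_{k_q}.$$
Terms with different index sets are orthogonal, so $\mathcal I_q$ has norm at most $(q!)^{-1/2}$. The term of degree $q$ is $\mathcal I_q\int\chi_x(t)X^{\otimes q}$, while $P_q(A_q)=\mathcal I_q\int\chi_\infty Y^{\otimes q}$.

Since $|\langle Y(x),Y(y)\rangle|\le C|R(x,y)|$, (5) gives
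$$\Big\|\int hY^{\otimes q}\Big\|^2\le C^qV\sup|h|^2.$$
This proves the bound on $P_q$. It also lets us replace $\chi_\infty$ by $\chi_x(t)$ in $P_q$.

Next, $X^{\otimes q}-Y^{\otimes q}=\sum_{i=0}^{q-1}X^{\otimes i}\otimes\varrho\otimes Y^{\otimes(q-1-i)}$. By (8),
$$|\langle\varrho(x),\varrho(y)\rangle|\le Cm_4Q(x,y)\le CT^2\delta^2=o(1).$$
In particular $|\langle X(x),X(y)\rangle|\le C|R|+o(1)$. Each of the $q$ terms has a factor $\varrho$ and at least one factor $X$ or $Y$. By (5), its integral against $\chi_x(t)$ has squared norm at most
$$C^q\iint m_4Q\,(|R|+o(1))=C^q\,o(m_4V).$$
The factor $(q!)^{-1/2}$ makes all these errors summable in $q$. ∎

Put $\tilde L=\sum w_k(\zeta_k^2-1)$ and $e(\omega)=(1,i\omega)\in\mathbb C^{1+d}$. Define a seminorm by
$$\sigma_q(A)^2=\frac{(2\pi)^d}{q!\,|D|^q}\int_{\substack{\omega_1,\dots,\omega_q\in D\\ \omega_1+\dots+\omega_q=0}}\big|A[e(\omega_1),\dots,e(\omega_q)]\big|^2\,d\omega_1\cdots d\omega_{q-1}.$$

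**Proposition 11.** *Let $A_3,\dots,A_m$ be fixed real symmetric forms of orders $3,\dots,m$, invariant under $O(d)$ acting on the last $d$ coordinates. Then $\|P_q(A_q)\|^2/V\to\sigma_q(A_q)^2$. If $\mathbb E\xi^4<\infty$, then $V^{-1/2}(\tilde L,P_3(A_3),\dots,P_m(A_m))$ converges to a centred Gaussian vector with independent components, of variances $\tau^2(\mathbb E\xi^4-1)$ and $\sigma_q(A_q)^2$.*

*Proof.* Write $A=A_q$.

*Variance.* The squared $\ell^2$ norm of the tensor $c_A$ is $\iint\langle A,R^{\otimes q}A\rangle$. Entries with a repeated index contribute at most $C\iint Q|R|=o(V)$.

Pairs at distance more than $K'$ contribute at most $CV\sup_{\operatorname{dist}>K'}|R|$, by (5) and $q\ge3$. At bounded distance, $R$ converges in normal coordinates to
$$R_\infty(x-y)=|D|^{-1}\int_De(\omega)\overline{e(\omega)}^{\mathsf T}e^{i\omega\cdot(x-y)}d\omega.$$
The choice of frames is irrelevant because $A$ is invariant. Letting $\lambda\to\infty$ and then $K'\to\infty$, we get
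$$\frac{\|P_q(A)\|^2}V\to\frac1{q!}\int_{\mathbb R^d}\langle A,R_\infty^{\otimes q}A\rangle=\sigma_q(A)^2.$$
The last step is Fourier inversion. It applies because the integrand is integrable and is the transform of a continuous function, namely a sum of convolutions of bounded compactly supported functions.

*Operator bound.* View $c_A$ as a matrix with $r$ row indices and $q-r$ column indices, where $1\le r<q$. We claim that its operator norm is $O(1)$.

The matrix is a finite combination of integrals $\int U(x)\otimes U'(x)\,dx$. Here $U$ and $U'$ are tensor products of the vectors $v^i(x)=(v_k^i(x))_k$, $0\le i\le d$. Apply Cauchy–Schwarz and (3) in all indices but the first, and (4) in the first. This gives $\int|\langle U(x),y\rangle|^2dx\le C|y|^2$, and the same holds for $U'$. The claim follows by Cauchy–Schwarz in $x$.

Consequently all contractions of $c_A$ with itself over $1,\dots,q-1$ indices have $\ell^2$ norm $O(\sqrt V)$, and
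$$\max_k\sum_{k_2,\dots,k_q}c_A(k,k_2,\dots,k_q)^2\le C. \tag{14}$$

*Gaussian inputs.* Our random vector is a function of the pairs $\mathbf y_k=(\zeta_k,\zeta_k^2-1)$: the $P_q$ use the first coordinates, and $\tilde L$ is linear in the second. Replace the $\mathbf y_k$ by independent centred Gaussian pairs with the same covariance. Then $\tilde L$ lies in the first Wiener chaos. Up to $o(\sqrt V)$ in $L^2$, $P_q$ is the multiple Wiener integral of $c_A/q!$.

Multiple integrals with convergent variances and vanishing contractions are asymptotically normal [NP]. For integrals of distinct orders, the convergence is joint and the limits are independent [PT]. After normalisation our contractions are $O(V^{-1/2})$, so the claim holds for Gaussian inputs.

*Replacement.* We use Lindeberg's method, as in [MOO, AP]. Fix a linear combination $\Psi$ of the normalised components, and replace the pairs one at a time. At step $k$ we have $\Psi=\Psi_k+\mathbf y_k\cdot D_k$, where $(\Psi_k,D_k)$ is independent of $\mathbf y_k$.

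For multilinear polynomials of bounded degree in independent standardised variables with bounded fourth moments, the $L^4$ and $L^2$ norms are comparable [MOO]. So (14) gives $\mathbb E|D_k|^4\le CV^{-2}$.

The first two moments of $\mathbf y_k$ match those of its replacement. By Taylor's formula, for every $\Lambda>0$ the total change in $\mathbb Ee^{i\Psi}$ is at most
$$C\Lambda^3V^{-1/2}+C\max\mathbb E|\mathbf y|^2\mathbf 1_{|\mathbf y|>\Lambda},$$
where the maximum is over the two laws. Since $\mathbb E\xi^4<\infty$, the variables $|\mathbf y|^2$ are uniformly integrable. Let $\lambda\to\infty$ and then $\Lambda\to\infty$. ∎

### Application to the nodal volume

Let $G^S(z)=\mathbb E\phi^S(z+\mathbf g)$. The factor of $\phi^S$ depending on $v$ differs from $|v|$ by at most $S^{-2}W(v)$. So, as $S\to\infty$, $G^S$ converges locally with all derivatives to
$$G(u,v)=(2\pi)^{-1/2}e^{-u^2/2}\,\mathbb E|v+\mathbf g'|,\qquad\mathbf g'\sim N\big(0,\tfrac{\mu_2}dI_d\big).$$
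From now on let $A_q^S=\nabla^qG^S(0)$ and $A_q=\nabla^qG(0)$.

By symmetry, $A_1^S=0$, and $A_2^S$ is diagonal and scalar on the gradient block. Hence $P_2(A_2^S)=0$ by (2). We have $G(0)=\rho$ and $\partial_u^2G(0)=-\rho$. The heat equation and homogeneity of $|v|$ give $\partial_{v_i}^2G(0)=\rho/\mu_2$. By (2), therefore, $\frac12c_{A_2}(k,k)=w_k$.

Put $U_S=\sum_{q\ge3}P_q(A_q^S)$, so that $\|U_S\|^2\le C_SV$. Propositions 9 and 10 give numbers $\epsilon_S\to0$ such that
$$\limsup_{\lambda\to\infty}\frac{\|Z^{\rm reg}-\mathbb EZ^{\rm reg}-\tilde L-U_S\|}{\sqrt{m_4V}}\le\epsilon_S. \tag{15}$$
The relation between $\xi_k$ and $\zeta_k$ also gives
$$\operatorname{sd}(L-\tilde L)=o(\sqrt{m_4V}). \tag{16}$$

## 6. Proofs of the main results

### Proof of Theorem 1

By $(\mathrm T_1)$, choose an admissible $T$ with $N\mathbb P(|\xi|>T)\to0$. Then $\mathbb P(\mathcal E)\to1$ and $m_4\to\mathbb E\xi^4$.

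*The constant $\sigma$.* Apply Proposition 11 to $U_S-U_{S'}$, controlling large $q$ by Proposition 10. With (15) this gives
$$\sum_{q\ge3}\sigma_q(A_q^S-A_q^{S'})^2\le C(\epsilon_S+\epsilon_{S'})^2.$$
Let $S'\to\infty$ and use Fatou's lemma. It follows that
$$\sigma^2:=\sum_{q\ge3}\sigma_q\big(\nabla^qG(0)\big)^2=\lim_{S\to\infty}\sum_{q\ge3}\sigma_q(A_q^S)^2<\infty. \tag{17}$$

Consider the polynomial $A_4[e(\omega_1),\dots,e(\omega_4)]$ on the subspace $\sum\omega_i=0$. Its value at the origin is $\partial_u^4G(0)=3\rho$, so it is nonzero almost everywhere. The domain of integration contains a neighbourhood of $(\omega,-\omega,\omega,-\omega)$ for any interior point $\omega$ of $D$. Hence $\sigma\ge\sigma_4(A_4)>0$.

*The limit law.* For fixed $S$, Propositions 10 and 11 give the joint Gaussian limit of $V^{-1/2}(U_S,\tilde L)$. Put $c_\lambda=\mathbb E[Z^{\rm reg}\mid\mathcal E]$. Letting $S\to\infty$ in (15) and using Proposition 7, we obtain the stated limit for $V^{-1/2}(Z-c_\lambda-\tilde L,\tilde L)$.

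By the classical CLT, $L/\sqrt V$ has the same limit law as $\tilde L/\sqrt V$. So (16) lets us replace $\tilde L$ by $L$. Since $(Z-c_\lambda)/\sqrt V$ has a nondegenerate centred normal limit, $m_\lambda=c_\lambda+o(\sqrt V)$.

*The centring.* By (13), $c_\lambda=\mathbb E[I(\psi_{S_0}\otimes b_*)\mid\mathcal E]+o(\sqrt V)$. Use (12), the bound $|\chi_x(t)|\le Ce^{-c|t|^2}$ and dominated convergence. This gives $c_\lambda/V\to G(0)=\rho$.

*Moments.* On a real-analytic manifold, every nonzero linear combination of eigenfunctions with $\lambda_k\le\lambda$ has nodal volume $O(\lambda)$ in the metric $g$ [JL]. Thus $Z\le CV$ always. Proposition 7 then gives $\|Z-Z^{\rm reg}\|=o(\sqrt V)$ conditionally on $\mathcal E$. Since $\tilde L$ and $U_S$ are orthogonal, (15) gives $\operatorname{Var}(Z\mid\mathcal E)\sim\sigma_\xi^2V$.

Under $(\mathrm T_2)$ we can choose $T$ with $\mathbb P(\mathcal E^c)=o(1/V)$. Removing the conditioning then changes the mean by $o(1)$ and the variance by $o(V)$. ∎

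### Proof of Theorem 2

Since $\mathbb E\xi^4=\infty$, every admissible $T$ tends to infinity, and so does $m_4$. Thus $U_S$ is negligible in (15). With Proposition 7 and (16), this gives constants $c_\lambda'$ such that
$$\frac{Z-L-c_\lambda'}{\sqrt{m_4V}}\to0\quad\text{in probability, conditionally on }\mathcal E. \tag{18}$$

(a) Fix $\epsilon\in(0,\frac12)$ and let $T=\inf\{t:N\mathbb P(|\xi|>t)\le\epsilon\}$. This $T$ is admissible by $(\mathrm T_1)$. Also $\mathbb P(\mathcal E^c)\le\epsilon$ and $N\mathbb P(|\xi|\ge T)\ge\epsilon$. We claim that $m_4V=O_\epsilon(B_\lambda^2)$.

Let $(\xi_k')$ be an independent copy of $(\xi_k)$. The sum $\sum w_k(\xi_k^2-\xi_k'^2)/B_\lambda$ is tight and has independent symmetric terms. Apply the Paley–Zygmund inequality to their signs, conditionally on their absolute values. This shows that $\sum w_k^2(\xi_k^2-\xi_k'^2)^2/B_\lambda^2$ is tight.

At least $cN$ indices have $|w_k|\ge c$. Summing over these, put
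$$\Xi=\sum\min(\xi_k^4,T^4)\,\mathbf 1_{\{|\xi_k|\ge3,\ |\xi_k'|\le2\}}.$$
Then $\Xi/B_\lambda^2$ is tight. Moreover $\mathbb E\Xi\ge c\max(m_4V,\epsilon T^4)$ and $\operatorname{Var}\Xi\le T^4\,\mathbb E\Xi$. By Paley–Zygmund again, $\mathbb P(\Xi\ge\frac12\mathbb E\Xi)\ge c_\epsilon>0$. So $\mathbb E\Xi=O_\epsilon(B_\lambda^2)$, which proves the claim.

By (18), $\limsup\mathbb P(|Z-L-c_\lambda'|>tB_\lambda)\le\epsilon$ for every $t>0$. Since $\epsilon<\frac12$, we may replace $c'_\lambda$ by a median of $Z-L$, which does not depend on $\epsilon$. Let $\epsilon\to0$.

(b) We have $0<\mathbb P(|\xi|>t)\le t^{-2}$. So there are arbitrarily large $T$ with $\mathbb P(|\xi|>T)\le\frac12\mathbb P(|\xi|>T/2)$. Along a sequence of such $T$, choose $\lambda$ with $N\mathbb P(|\xi|>T/2)\to1/3$. Then $T$ is admissible by $(\mathrm T_1)$, and $m_4V\ge cT^4$.

Conditionally on $\mathcal E$, we have $\mathbb E\tilde L=0$, $\mathbb E\tilde L^2\sim\tau^2m_4V$, and
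$$\mathbb E\tilde L^4\le C(m_4V)^2+CT^4m_4V\le C(m_4V)^2.$$
So every subsequential limit of $\tilde L/\sqrt{m_4V}$ has variance $\tau^2>0$.

Suppose that $(Z-c_\lambda)/\sqrt V$ were tight. Since $\mathbb P(\mathcal E)\ge1/2$ and $m_4\to\infty$, (16) and (18) would force all these limits to be constants. This is a contradiction. ∎

### Proof of Corollary 3

Take $M=\mathbb R/2\pi\mathbb Z$ with its standard basis, and $a=0$. Then $Z=\mathcal N_{\lfloor\lambda\rfloor}$ and $V=2\pi\lambda$. Condition $(\mathrm T_1)$ always holds, and $(\mathrm T_2)$ holds if $\mathbb E\xi^4<\infty$. For $\lambda=n$, both coefficients of frequency $k$ have weight $(3k^2/n^2-1)/(2\sqrt3)$, and $\tau^2V=2n/15$.

Theorem 1 gives (a); its Gaussian case identifies $2\pi\sigma^2=c_G-4/15$. Part (b) is Theorem 2(b).

In case (c), $\xi^2-1$ is centred and lies in the normal domain of attraction of an $\alpha/2$-stable law. So there is a constant $z$ with $\operatorname{Re}z>0$ such that $\log\mathbb Ee^{it(\xi^2-1)}\sim-zt^{\alpha/2}$ as $t\downarrow0$, with the conjugate formula for $t<0$. Summing over the weights gives a Riemann sum, so $n^{-2/\alpha}L$ converges to a nondegenerate $\alpha/2$-stable law. Now apply Theorem 2(a). ∎
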